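\documentclass[letterpaper,leqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\on}{\mathrm{on}}
\newcommand{\off}{\mathrm{off}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title[The Klainerman-Machedon bound for all $\beta$]{The Klainerman-Machedon Bound for the BBGKY Hierarchy at the Gross-Pitaevskii Scaling}
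\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ bosons in $\R^3$ with pair interaction $N^{-1}V_N$, where $V_N\geq 0$ is bounded in $L^1$. This covers $N^{3\beta-1}V(N^\beta\cdot)$ for every $\beta>0$, including the Gross-Pitaevskii scaling $\beta=1$. Assuming only the standard moment bound on the initial energy, we prove that the BBGKY hierarchy itself obeys the Klainerman-Machedon space-time bound, uniformly in $N$, at all frequencies up to a constant times $N^{2/3}$. In particular, every limit point obeys the conjectured bound. Earlier proofs required $\beta<1$, and beyond $\beta<3/5$ they rested on assumed a priori estimates. For $2/3<\beta\leq 1$ we show that the exponent $2/3$ is optimal, and that those a priori estimates fail for condensates.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In a Bose-Einstein condensate, almost all particles of a cold dilute gas share one wave function, which is expected to solve the cubic nonlinear Schr\"odinger equation (NLS). The microscopic model is the linear equation
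\begin{equation}\label{E:Nbody}
i\partial_t\psi_N=H_N\psi_N,\qquad H_N=-\sum_{j=1}^N\triangle_{x_j}+\frac1N\sum_{i<j}V_N(x_i-x_j),
\end{equation}
for a normalized symmetric $\psi_N\in L^2(\R^{3N})$. The usual choice is $V_N=N^{3\beta}V(N^\beta\cdot)$ with $V\geq0$, and $\beta=1$ is the Gross-Pitaevskii scaling. The marginal densities $\gamma_N^{(k)}=\Tr_{k+1,\dots,N}|\psi_N\ra\la\psi_N|$ solve the BBGKY hierarchy
\begin{align*}
i\partial_t\gamma_N^{(k)}+[\triangle_{\bx_k},\gamma_N^{(k)}]
={}&\frac1N\sum_{i<j\leq k}[V_N(x_i-x_j),\gamma_N^{(k)}]\\
&+\frac{N-k}{N}\sum_{j=1}^kB_{N,j,k+1}\gamma_N^{(k+1)}.
\end{align*}
Here $B_{N,j,k+1}=\int V_N(h)(B^+_{h,j}-B^-_{h,j})\,dh$, where
\[
(B^+_{h,j}\gamma^{(k+1)})(\bx_k;\bx_k')=\gamma^{(k+1)}(\bx_k,x_j+h;\bx_k',x_j+h),
\]
and $B^-_{h,j}$ is defined with $x_j'+h$ in place of $x_j+h$.

Erd\"os, Schlein, and Yau \cite{ESY1,ESY2,ESY3} derived the NLS by passing to the limit in this hierarchy; see \cite{Pickl,BOS,BS} for other methods. They first reduce to data with
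\begin{equation}\label{E:hyp}
\la\psi_N(0),H_N^n\psi_N(0)\ra\leq (E_0N)^n\quad\text{for all }n\geq1.
\end{equation}
They then show that the limit points solve the Gross-Pitaevskii hierarchy
\begin{equation}\label{E:GP}
i\partial_t\gamma^{(k)}+[\triangle_{\bx_k},\gamma^{(k)}]=c_0\sum_{j=1}^kB_{j,k+1}\gamma^{(k+1)},\qquad B_{j,k+1}=B^+_{0,j}-B^-_{0,j},
\end{equation}
and finally prove uniqueness for \eqref{E:GP}. Klainerman and Machedon \cite{KM} found a short proof of uniqueness among solutions with
\begin{equation}\label{E:KM}
\int_0^T\|R^{(k)}B_{j,k+1}\gamma^{(k+1)}(t)\|_{L^2_{\bx,\bx'}}dt\leq C^k,\qquad R^{(k)}=\prod_{i=1}^k|\nabla_{x_i}||\nabla_{x_i'}|.
\end{equation}
This raises the following question, known as the Klainerman-Machedon conjecture.

\begin{problem}[{\cite{KM}, \cite[Conjecture 1]{CH1}}]\label{P:KM}
Deduce \eqref{E:KM} for the limit points from the $N$-body dynamics, for all $\beta\in(0,1]$.
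\end{problem}

We solve Problem \ref{P:KM} for data satisfying \eqref{E:hyp}, and we do so at finite $N$. Let $S=(1-\triangle)^{1/2}$, and let $P_{\leq M}$ be the Littlewood-Paley projection to frequencies $\lesssim M$. We write $S^{(k)}$ and $P^{(k)}_{\leq M}$ for their products over the $2k$ variables $\bx_k,\bx_k'$.

\begin{theorem}[Main Theorem I]\label{T:main}
Let $V_N\geq0$ be bounded and even, with $\|V_N\|_{L^1}\leq b_0$, and assume \eqref{E:hyp}. There are constants $C$ and $c_k>0$, $k\geq1$, depending only on $b_0$ and $E_0$, such that whenever
\[
1\leq M\leq c_kN^{2/3},
\]
we have
\begin{equation}\label{E:main-energy}
\sup_t\Tr P^{(k)}_{\leq M}S^{(k)}\gamma_N^{(k)}(t)\leq C^k
\end{equation}
and, for all $T>0$, $j\leq k$ and almost every $h\in\R^3$,
\begin{equation}\label{E:main}
\int_0^T\|P^{(k)}_{\leq M}S^{(k)}B^\pm_{h,j}\gamma_N^{(k+1)}(t)\|_{L^2_{\bx,\bx'}}dt\leq C^k(1+T).
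\end{equation}
Consequently \eqref{E:main} also holds with $B_{N,j,k+1}$ in place of $B^\pm_{h,j}$.
\end{theorem}

\begin{corollary}\label{C:limit}
Under the same assumptions, every limit point of $\{\gamma_N^{(k)}\}$ (see Appendix \ref{A:top}) satisfies \eqref{E:KM} for every finite $T$. This applies to $V_N=N^{3\beta}V(N^\beta\cdot)$ for every $\beta>0$ and every even $0\leq V\in L^1\cap L^\infty$.
\end{corollary}

The two-dimensional version of Problem \ref{P:KM} was solved by Kirkpatrick, Schlein, and Staffilani \cite{KSS}. In $\R^3$, T.~Chen and Pavlovi\'c \cite{CP} treated $\beta<1/4$ and X.~Chen \cite{Chen} treated $\beta\leq2/7$. X.~Chen and Holmer then reached $\beta<2/3$ in \cite{CH1} and $\beta<1$ in \cite{CH2}, which is the closest earlier work. At finite $N$, these two papers estimate the frequency localized norm for fixed $M$ and $N\geq N_0(M)$; the cutoff is removed in \cite{CH1} for $\beta<2/5$. Both assume a priori estimates on the solution. In \cite{CH1} the assumption is \eqref{E:main-energy} without the cutoff, which is known for $\beta<3/5$ \cite{EESY,ESY1}. In \cite{CH2} it is a family of bounds on marginals divided by a correlation factor, and this family contains
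\begin{equation}\label{E:CHhyp}
\sup_t\frac1N\Tr S_{x_1}S_{x_1'}S^{(1)}\gamma_N^{(1)}(t)\leq C.
\end{equation}
Our second theorem shows that the frequency range in Theorem \ref{T:main} is optimal. It also shows that, for $\beta>2/3$, neither assumption holds for a condensate satisfying \eqref{E:hyp}.

\begin{theorem}[Main Theorem II]\label{T:sharp}
Let $V_N=N^{3\beta}V(N^\beta\cdot)$ with $2/3<\beta\leq1$, where $0\leq V\in L^1\cap L^\infty$ is even and not zero. Let $M=M(N)$ satisfy $N^{2/3}\leq M=o(N^\beta)$.

\textup{(i)} There are data satisfying \eqref{E:hyp}, and $c,T_0>0$, such that for large $N$
\[
\|P^{(3)}_{\leq M}R^{(3)}B_{N,1,4}\gamma_N^{(4)}(t)\|_{L^2_{\bx,\bx'}}\geq c\,M^{3/2}N^{-1},\qquad 0\leq t\leq T_0.
\]

\textup{(ii)} Suppose that \eqref{E:hyp} holds and that $\gamma_N^{(1)}(0)\to|\phi\ra\la\phi|$ in trace norm. Then for large $N$, both $\Tr P^{(2)}_{\leq M}S^{(2)}\gamma_N^{(2)}(0)$ and the left side of \eqref{E:CHhyp} are at least $cM^3N^{-2}$.
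\end{theorem}

For the potentials treated in \cite{ESY1,ESY2,ESY3}, the conclusion of Corollary \ref{C:limit} can also be read off after the fact. One identifies the limit as a superposition of NLS solutions by unconditional uniqueness \cite{ESY1,CHPS}, and applies Strichartz estimates for the NLS. That argument presupposes the uniqueness which \eqref{E:KM} is meant to supply, and it gives nothing at finite $N$. Our proof does not use the limiting equation. Together with the convergence to \eqref{E:GP} proved in \cite{ESY3}, it makes the uniqueness theorem of \cite{KM} applicable at $\beta=1$.

Space-time estimates uniform in $N$ are known for the Hartree-Fock-Bogoliubov approximation of \eqref{E:Nbody} \cite{GM,CDGMZ,Huang}. For the exact dynamics, Grillakis and Margetis \cite{GMar} obtained estimates of Morawetz type, at lower regularity than \eqref{E:main}. We do not prove that \eqref{E:main} holds with a constant independent of $T$. Our constants $c_k$ depend on $k$, and hard cores are not covered.

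\subsection{Organization of the Paper}

In \S\ref{S:field} we rewrite the hierarchy in terms of the field operator $u$, a point of view that goes back to Hepp \cite{Hepp}. By \eqref{E:hyp}, no particle carries a momentum much larger than $N^{1/2}$, except through the short-range correlations. These look like $(N|x_i-x_j|)^{-1}$, and two derivatives of this function, cut off at frequency $M$, have $L^2$ norm about $M^{3/2}/N$. This is the source of the exponent $2/3$.

In \S\ref{S:energy} we control the correlations by running the dynamics in imaginary time for a time of order $1/N$. Since $V_N\geq0$, the heat semigroup is dominated by the free one. Hence no smallness of the potential is needed at $\beta=1$, and no correlation factor has to be divided out.

In \S\ref{S:main} we treat the frequencies below $N^{1/2}$, where $u$ solves an operator-valued cubic NLS, and prove Theorem \ref{T:main}. We split $u$ according to its distance from the characteristic surface, in the manner of Bourgain, and use time intervals whose length depends on the frequency, as in \cite{KoTz}. A bootstrap with two rounds replaces the Duhamel-Born series and the board game. Theorem \ref{T:sharp} is proved in \S\ref{S:sharp}. The collapsing and Strichartz estimates used throughout are collected in \S\ref{S:tools}, which depends only on the notation of \S\ref{S:field}.

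\section{The BBGKY Hierarchy in Terms of the Field Operator}\label{S:field}

Let $\mathcal F$ be the bosonic Fock space over $L^2(\R^3)$, with annihilation operators $a_x$. Set $u(x)=N^{-1/2}a_x$, so that
\begin{equation}\label{E:CCR}
[u(x),u^*(y)]=N^{-1}\delta(x-y),\qquad [u(x),u(y)]=0.
\end{equation}
We write $u(f)=\int\bar fu$. Put $v=V_N/N$, and let $\cH$ act on the $n$-particle sector as $\sum_{i\leq n}S_i^2+\sum_{i<j\leq n}v(x_i-x_j)$. Let $\cH_0$ be the same operator with $v=0$. Then
\begin{equation}\label{E:energy}
\|Su\Theta\|_{L^2}^2+\frac12\iint V_N(x-y)\|u(x)u(y)\Theta\|^2dx\,dy=\frac1N\la\Theta,\cH\Theta\ra .
\end{equation}
For $E\geq1$, let $\cM_E$ be the range of $\Pi=\mathbf 1(\cH\leq EN)$. Condition \eqref{E:hyp} says that $\Psi=\psi_N(0)$ lies in $\cM_E$ with $E=E_0+1$. On vectors with at most $EN$ particles, $\|u\Theta\|_{L^2}\leq\sqrt E\|\Theta\|$. By duality, if $G(y)$ has at most $EN-1$ particles,
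\begin{equation}\label{E:row}
\Big\|\int u^*(y)G(y)\,dy\Big\|\leq\sqrt E\,\|G\|_{L^2}.
\end{equation}

Write $u^k\Theta$ for the $\mathcal F$-valued function $u(x_1)\cdots u(x_k)\Theta$. With $\Psi(t)=e^{-it\cH}\Psi$,
\begin{equation}\label{E:marg}
\gamma_N^{(k)}(t,\bx_k;\bx_k')=\nu_k\la u^k\Psi(t)(\bx_k'),u^k\Psi(t)(\bx_k)\ra,\quad \nu_k=\frac{N^k(N-k)!}{N!}\leq e^k.
\end{equation}
The hierarchy is encoded in the identity
\begin{equation}\label{E:hier}
u^k\cH=(\cH+\cS_k)u^k+\cW_k,\qquad \cS_k=\sum_{i\leq k}S_i^2,
\end{equation}
where
\[
\cW_k=\sum_{i<j\leq k}v(x_i-x_j)u^k+\cW_k',\qquad \cW_k'=\sum_{i\leq k}\int V_N(x_i-y)u^*(y)u(y)\,dy\;u^k.
\]
For $\Psi\in\cM_E$ the vector $\Psi_s=e^{s\cH}\Psi$ is again in $\cM_E$, and \eqref{E:hier} gives
\begin{equation}\label{E:duh}
u^k\Psi=e^{-\tau(\cH+\cS_k)}u^k\Psi_\tau-\int_0^\tau e^{-s(\cH+\cS_k)}\cW_k\Psi_s\,ds.
\end{equation}

We use difference quotients in place of derivatives. For a parameter $\epsilon\in[N^{-1/6},1]$, set $M_*=(\epsilon N)^{2/3}$ and
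\[
\bD f=\big(f,\ M_*(f(\cdot+e_l/M_*)-f)\ \text{for }l=1,2,3\big).
\]
The symbol satisfies $|\bD(\xi)|\leq\la\xi\ra$ everywhere, and $|\bD(\xi)|\gtrsim\la\xi\ra$ for $|\xi|\leq M_*$.

Next we define norms that measure groups of particles at fixed relative positions. A \emph{cluster} of size $n$ is an operator $U(y)=\prod_{i\leq n}u(y+h_i)$ with arbitrary shifts $h_i$. A \emph{configuration} $\cC$ is a list of sizes $n_1,\dots,n_l\geq2$, $l\geq0$, together with at most one \emph{marked} size $n_0\geq2$. The marked size carries an exponent $r\in[2,\infty]$ with $n_0r\geq6$. For a Hilbert space $\mathfrak K$ and $\Theta\in\mathfrak K\otimes\mathcal F$, put
\begin{gather*}
\|\Theta\|_\cC=w_\cC^{-1}\sup_{\text{shifts}}\|U_0(y_0)U_1(y_1)\cdots U_l(y_l)\Theta\|_{L^r_{y_0}L^2_{y_1,\dots,y_l}},\\
w_\cC=N^{\frac{n_0}4-\frac3{2r}}\prod_{c=1}^lN^{\frac{n_c-2}4}.
\end{gather*}
If nothing is marked, we omit $U_0$, $y_0$ and the first factor of $w_\cC$. Adding a particle to any cluster multiplies $w_\cC$ by $N^{1/4}$. Absorbing the variables $\bx_k$ into $\mathfrak K$, we set
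\[
\|\Theta\|_{k,\cC}=\|\bD^{\otimes k}u^k\Theta\|_\cC,\qquad |\Theta|_k=\|\Theta\|_{k,\emptyset}.
\]
For a function $G(y_0)$ and an unmarked $\cC$, the norm $\|G\|_{r;k,\cC}$ is defined in the same way, with $G(y_0)$ in place of $U_0(y_0)\Theta$. We write $\|G\|_{r;k}$ when $\cC=\emptyset$.

By Lemma \ref{L:cluster}, $\|\Psi\|_\cC\leq C_\cC e^E\|\Psi\|$ on $\cM_E$. In particular, for a unit vector $\Psi\in\cM_E$ and clusters $U^{[n]}$ of size $n$,
\begin{equation}\label{E:pairs}
\|U^{[2]}\Psi\|_{L^2}+\|U^{[3]}\Psi\|_{L^2}\lesssim1,\qquad\|U^{[2]}\Psi\|_{L^\infty}\lesssim N^{1/2}.
\end{equation}

Suprema over shifts are essential suprema. Constants may depend on $b_0$ and $E$, except in \S\ref{SS:low} and \S\ref{SS:sharp}, where the dependence on $E$ is displayed. Dependence on $k$ or $\cC$ is shown by subscripts, and $N\geq N_0(k)$ is always assumed. The letters $K,L$ denote dyadic numbers $\geq1$. The multiplier of $P_{\leq L}$ equals $1$ for $|\xi|\leq L$ and vanishes for $|\xi|\geq2L$. We set $P_1=P_{\leq1}$, $P_L=P_{\leq L}-P_{\leq L/2}$, $u_L=P_Lu$, and $u_{\leq L}=P_{\leq L}u$.

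\section{Energy Estimates and Correlation Structure}\label{S:energy}

\subsection{Estimate for the Low Frequencies}\label{SS:low}

We start with a frequency truncated version of the energy estimates of \cite{EESY,ESY1}.

\begin{lemma}\label{L:low}
Let $m=Se^{-S^2/N}$. For $N\geq N_0(k)$, all $E\geq1$ and all $\Psi\in\cM_E$, we have $\|m^{\otimes k}u^k\Psi\|\leq(5E)^{k/2}\|\Psi\|$.
\end{lemma}

\begin{proof}
Let $\xi_k=m^{\otimes k}u^k\Psi$, and let $f_k^2$ be the supremum of $N^{-1}\la\xi_k,\cH\xi_k\ra$ over unit vectors $\Psi\in\cM_E$. It is finite because $v$ is bounded. Put $f_{-1}=1$. By \eqref{E:energy}, $\|\xi_k\|\leq f_{k-1}$. Pairing \eqref{E:hier} with $m^{\otimes k}\xi_k$ gives
\[
\la\xi_k,\cH\xi_k\ra\leq ENf_{k-1}^2+|\la m^{\otimes k}\xi_k,\cW_k\Psi\ra|.
\]
A summand of $\cW_k'$ contributes
\[
\iint V_N(x_1-y)\la u(y)m_1\xi_k,\,u(y)u(x_1)\xi_{k-1}\ra\,dx_1dy .
\]
Apply Cauchy-Schwarz. By \eqref{E:energy}, the second factor is $\lesssim f_{k-1}$. By \eqref{E:trace} and $\int m(p)^2\la P-p\ra^{-2}dp\lesssim N^{3/2}$, the first is $\lesssim N^{3/4}f_k$. In the same way, since $\int m(p)^2m(P-p)^2dp\lesssim N^{7/2}$, a pair term contributes at most
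\[
N^{-1}\|V_N^{1/2}m_1m_2\xi_k\|\,\|V_N^{1/2}u(x_1)u(x_2)\xi_{k-2}\|\lesssim N^{3/4}f_{k-1}f_{k-2}.
\]
Hence $f_k^2\leq Ef_{k-1}^2+Ck^2N^{-1/4}f_{k-1}(f_k+f_{k-2})$. For $Ck^2N^{-1/4}\leq1$ this gives $f_k^2\leq4Ef_{k-1}^2+f_{k-2}^2$. Since $f_0^2\leq E$, induction yields $f_k^2\leq(5E)^{k+1}$.
\end{proof}

\subsection{Estimate up to Frequency $N^{2/3}$}\label{SS:sharp}

Let $0<s\leq1$ and $\mu=\min(s^{-1/2},M_*)$. The kernel $Q$ of $\bD e^{-sS^2}$, or of $\bD e^{-s(2-\triangle/2)}$, satisfies
\begin{equation}\label{E:Q}
\|Q\|_{L^1}\lesssim\mu,\qquad\|Q\|_{L^2}\lesssim\mu s^{-3/4}.
\end{equation}
Without $\bD$, these bounds hold with $1$ in place of $\mu$. Define
\[
\varpi(s)=N^{-1}\mu^2s^{-3/4}+N^{-1/2}\mu s^{-3/4}+N^{1/4}\mu.
\]
For $\tau\leq(k+2)/N$,
\begin{equation}\label{E:varpi}
\int_0^\tau\varpi(s)\,ds\leq C_k\big(M_*^{3/2}N^{-1}+M_*^{1/2}N^{-1/2}+N^{-1/4}\big)\leq C_k\epsilon .
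\end{equation}

\begin{lemma}\label{L:step}
For $k\geq1$,
\[
\|\bD^{\otimes k}e^{-s(\cH+\cS_k)}\cW_k\Theta\|_\cC\leq C_{k,\cC}\,\varpi(s)\max_{k'<k,\ \cC'}\|\Theta\|_{k',\cC'},
\]
where $\cC'$ runs over finitely many configurations determined by $\cC$. The same holds for functions $G(y_0)$ and the norms $\|\cdot\|_{r;k,\cC}$.
\end{lemma}

\begin{proof}
By Lemma \ref{L:cluster}(a) we may drop $e^{-s\cH}$. In each summand of $\cW_k$ we also drop $e^{-sS_i^2}$ for the variables that do not enter the potential. By Minkowski's inequality it suffices to replace $V_N$ by a point mass at some $h$. Let $G_1(y)$ denote the pair $u(y)u(y+h)$ applied to $\Theta$, together with the remaining factors $\bD u(x_l)$.

A pair term is then $N^{-1}\int Q(x_i-y)Q(x_j-y-h)G_1(y)\,dy$. By Young's inequality it costs $N^{-1}\|Q\|_{L^1}\|Q\|_{L^2}$, and it adds a cluster of size two to $\cC$.

A summand of $\cW_k'$ is $\int Q(x_i-y-h)u^*(y)G_1(y)\,dy$. Move the clusters of $\cC$ to the right of $u^*(y)$ by \eqref{E:CCR}. Each commutator identifies $y$ with a point of some cluster, which thereby gains one particle. After taking the $L^2_{x_i}$ norm, it costs $N^{-1}\|Q\|_{L^2}N^{1/4}$. To the remaining term we apply \eqref{E:creation} and integrate in $x_i$. The first part of \eqref{E:creation} adds a cluster of size two and costs $N^{-1/2}\|Q\|_{L^2}$. The second part adds a cluster of size three and costs $\|Q\|_{L^1}N^{1/4}$. The outer $L^r$ norm is handled by Minkowski's inequality in $L^{r/2}$. By \eqref{E:Q}, each cost is $\lesssim\varpi(s)$.
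\end{proof}

\begin{proposition}\label{P:energy}
For all $E\geq1$ and all unit vectors $\Psi\in\cM_E$,
\begin{equation}\label{E:A}
\|\Psi\|_{k,\cC}\leq C_{k,\cC}\,e^{(k+1)E},\qquad|\Psi|_k\leq(3^k+C_k\epsilon)e^{(k+1)E}.
\end{equation}
If $\epsilon$ is small depending on $k\geq1$, then for all $\Theta\in\mathcal F$ and $j\leq k$,
\begin{equation}\label{E:spect}
|e^{-(k+2)\cH/N}\Theta|_j\leq C^k\|\Theta\|.
\end{equation}
\end{proposition}

\begin{proof}
Use \eqref{E:duh} with $\tau=1/N$, and note that $\|\Psi_s\|\leq e^E$. By Lemmas \ref{L:cluster}(b) and \ref{L:low}, the first term has norm at most $C_\cC(5E)^{k/2}e^E\leq C_\cC3^ke^{(k+1)E}$, where $C_\emptyset=1$. By Lemma \ref{L:step}, \eqref{E:varpi} and induction on $k$, the integral has norm at most $C_{k,\cC}\,\epsilon\,e^{kE}e^E$. This proves \eqref{E:A}.

For \eqref{E:spect}, split $\Theta$ into spectral pieces with $(E-1)N<\cH\leq EN$, $E\in\mathbb N$. Apply \eqref{E:A} to each piece and sum $e^{(k+1)E-(k+2)(E-1)}$ over $E$.
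\end{proof}

\subsection{Estimate for the Correlation Part}

We now compare one or two particles with particles that are decoupled from all the others. Let $H^{(1)}=S^2$ and $H^{(2)}=S_1^2+S_2^2+v(x_1-x_2)$. For two particles we use the coordinates $x_{1,2}=x\pm h/2$, and write
\[
\Lambda_h(x)=u(x+\tfrac h2)u(x-\tfrac h2),\quad H^{(2)}=(2-\tfrac12\triangle_x)+\mathsf h,\quad\mathsf h=-2\triangle_h+v(h).
\]
The kernel $p_s(h,h')$ of $e^{-s\mathsf h}$ is nonnegative and is bounded by the kernel of $e^{2s\triangle}$. For $d=1,2$ and $\tau=(k+2)/N$, define the \emph{correlation part}
\[
\cR^d=u^d-e^{-\tau(H^{(d)}+\cH)}u^de^{\tau\cH}.
\]

\begin{proposition}\label{P:corr}
Let $0\leq j\leq k$, $r\in\{2,3,6,\infty\}$, $(d+1)r\geq6$, and $w=N^{\frac{d+1}4-\frac3{2r}}$. For unit vectors $\Psi\in\cM_E$, and uniformly in $h$ when $d=2$,
\[
\|\bD_x\cR^d\Psi\|_{r;j}\leq C_k\,\epsilon\,w,\qquad\|\cR^d\Psi\|_{r;j}\leq C_kN^{-2/3}w.
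\]
\end{proposition}

\begin{proof}
For $0\leq\sigma\leq\tau$, let $R(\sigma)=u^d\Psi_{\tau-\sigma}-e^{-\sigma(H^{(d)}+\cH)}u^d\Psi_\tau$. Then $R(0)=0$ and $R(\tau)=\cR^d\Psi$. By \eqref{E:hier},
\[
(\partial_\sigma+H^{(d)}+\cH+\cS_j)\,u^jR=-\cW_jR-u^j\cW_d'\Psi_{\tau-\sigma}.
\]
We bound $\sup_{\sigma,h}\|\bD_xR(\sigma)\|_{r;j,\cC}$ for all unmarked $\cC$, by induction on $j$ and Duhamel's formula. The operator $e^{-sH^{(d)}}$ is a contraction in these norms. Hence the term $\cW_jR$, which is absent for $j=0$, is controlled by Lemma \ref{L:step} and the induction hypothesis.

Consider the last term, and again drop $e^{-s\cH}$. After $\bD_xe^{-sH^{(d)}}$ is applied, each summand of $\cW'_d\Psi_{\tau-\sigma}$ is an average, of total mass at most $b_0$, of functions
\[
\int Q(x-y)u^*(y+h')G(y)\,dy.
\]
Here $G(y)$ is a cluster of size $d+1$ applied to $\Psi_{\tau-\sigma}$. Move the $j$ single annihilators and the clusters of $\cC$ to the right of $u^*$. We estimate the resulting terms by \eqref{E:A}, with the cluster at $y$ marked. Relative to $w$, their sizes are as follows.
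\begin{itemize}
\item A commutator with $u(x_i)$ produces the kernel $N^{-1}Q(x-y)Q'(x_i-y-h')$, where $Q'$ is the kernel of $\bD e^{-sS_i^2}$. Take the $L^2_{x_i}$ norm first and then use Young's inequality in $L^r_x$. The cost is $N^{-1}\|Q\|_{L^1}\|Q'\|_{L^2}$.
\item A commutator with a cluster of size $n_c$ merges it with $G$ into a marked cluster of size $d+n_c$. The ratio of the weights is $N^{(n_c-1)/4}/N^{(n_c-2)/4}$. By Young's inequality in $L^{r/2}$, the cost is $N^{-1}\|Q\|_{L^2}N^{1/4}$.
\item By \eqref{E:creation}, the remaining term costs $N^{-1/2}\|Q\|_{L^2}+N^{1/4}\|Q\|_{L^1}$.
\end{itemize}
The total is $\lesssim\varpi(s)$, and \eqref{E:varpi} gives the first estimate. Without $\bD_x$, the factor $\mu$ disappears from the bounds on $Q$. The total is then $\lesssim N^{-1}\mu s^{-3/4}+N^{-1/2}s^{-3/4}+N^{1/4}$, whose integral over $[0,\tau]$ is at most $C_kN^{-2/3}$.
\end{proof}

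The following consequence expresses $\Lambda_h$ through fields of frequency $\lesssim N^{1/2}$. Put $\tilde u=e^{-S^2/N}u$.

\begin{corollary}\label{C:rep}
Uniformly in $h$, and up to an error of norm $O(N^{-1/2})$ from $\cM_E$ to $L^2_x(\mathcal F)$,
\begin{equation}\label{E:rep}
\Lambda_h=\int p_{1/N}(h,h')\,e^{-(2-\triangle_x/2)/N}e^{-2\cH/N}\,\tilde u(x+\tfrac{h'}2)\tilde u(x-\tfrac{h'}2)\,e^{2\cH/N}dh'.
\end{equation}
\end{corollary}

\begin{proof}
Apply Proposition \ref{P:corr} with $k=0$ and $d=r=2$. It remains to replace $e^{-2\mathsf h/N}$ by $e^{-\mathsf h/N}e^{2\triangle_h/N}$. By Duhamel's formula, $e^{-\mathsf h/N}-e^{2\triangle_h/N}$ maps $L^\infty$ to $L^1$ with norm at most $N^{-1}\|v\|_{L^1}\lesssim N^{-2}$. The operator $e^{-\mathsf h/N}$ maps $L^1$ to $L^\infty$ with norm $\lesssim N^{3/2}$. By \eqref{E:pairs}, the replacement costs $O(N^{-1/2})$.
\end{proof}

\section{Proof of Theorem \ref{T:main}}\label{S:main}

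\subsection{Space-time Estimates for the Field}

A \emph{field} is an operator-valued function of the form $f(t,x)=e^{it\cH}f(0,x)e^{-it\cH}$. We extend $u$ and $\Lambda_h$ to fields in this way. Taking suprema over unit vectors $\Psi\in\cM_E$, define
\begin{gather*}
\|f\|_p=\sup_\Psi\|f(0,\cdot)\Psi\|_{L^p_x},\qquad
[f]_\delta=\sup_\Psi\Big(\frac1\delta\int_0^\delta\|f(t)\Psi\|_{L^2_x}^2dt\Big)^{1/2}.
\end{gather*}
Since $\cM_E$ is invariant under time and space translations, convolution in $(t,x)$ with a finite measure is bounded in these norms. Also $[f]_\delta\leq\|f\|_2$, and $[f]_{\delta'}\lesssim[f]_\delta$ when $\delta'\gtrsim\delta$.

Let $\omega$ be the Fourier variable corresponding to $i\partial_t$. It measures the energy that a field removes. Thus a field supported in $\omega\geq-\lambda N$ maps $\cM_E$ into $\cM_{E+\lambda}$. Fourier supports add under products and change sign under adjoints.

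With $\sL=i\partial_t-S^2$, identity \eqref{E:hier} for $k=1$ reads
\[
\sL u=F,\qquad F(x)=\int V_N(h)\,u^*(x+h)u(x+h)u(x)\,dh .
\]
By \eqref{E:energy}, $\|u_L\|_2\lesssim L^{-1}$. We also have
\begin{equation}\label{E:F}
\|P_{\leq L}F\|_2\lesssim1+L^{3/2}N^{-1/2},\qquad\|P_{\leq L}F\|_\infty\lesssim L^{3/2}.
\end{equation}
Both bounds follow from \eqref{E:creation} and \eqref{E:pairs}, with $Q$ the kernel of $P_{\leq L}$. For the second, write $y'=y+z$ in \eqref{E:creation} and use $\int\sup_y|Q(y)Q(y+z)|\,dz\lesssim L^3$.

Choose smooth cutoffs $\theta$ and $\chi$. The function $\theta$ equals $1$ on $[\frac18,6]$ and is supported in $[\frac1{16},7]$. The function $\chi$ equals $1$ on $[-6,6]$ and is supported in $[-7,7]$. Define $u_1^\on=0$, and
\begin{align*}
u_L^\on&=\theta(\omega/L^2)u_L\quad(L\geq2),& u_L^\off&=u_L-u_L^\on,\\
\mathsf a_L&=\chi(\omega/L^2)u_{\leq L},&\mathsf r_L&=u_{\leq L}-\mathsf a_L.
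\end{align*}
The field $u_L^\on$ lowers the energy by at least $L^2/16$. It therefore preserves $\cM_E$, and it vanishes on $\cM_E$ if $L>4\sqrt{EN}$.

For $L\geq2$, the field $u_L^\off$ is obtained from $P_LF$ by the multiplier $(1-\theta(\omega/L^2))/(\omega-\la\xi\ra^2)$, smoothly localized near the support of $P_L$. After parabolic rescaling, this multiplier is $L^{-2}$ times a function whose derivatives of all orders are uniformly in $L^2(\R^4)$. So its kernel has $L^1$ norm $O(L^{-2})$. The same argument applies to $\mathsf r_L$. By \eqref{E:F},
\begin{equation}\label{E:off}
\|u_L^\off\|_2+\|\mathsf r_L\|_2\lesssim\eta(L):=L^{-2}+(LN)^{-1/2},\qquad\|u_L^\off\|_\infty\lesssim L^{-1/2}.
\end{equation}

Finally, let $\bP_{\leq K}=\chi(\omega/K^2)P_{\leq K}$ and $\bP_{>K}=1-\bP_{\leq K}$. For $\frac12<a\leq2$ we consider the statement
\begin{equation}\tag{$\mathrm F_a$}
L^{-a}[\sL u_L^\on]_{L^{-a}}\lesssim L^{-1}\quad\text{for all }L.
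\end{equation}
It says that $u_L^\on$ behaves like a free wave on time intervals of length $L^{-a}$.

\begin{proposition}\label{P:core}
The statement $(\mathrm F_{5/9})$ holds. Moreover, for $K\leq\sqrt N$,
\begin{equation}\label{E:core}
\sup_h\,[\bP_{>K}\Lambda_h]_1\lesssim K^{-6/5}+K^{-1/2}N^{-1/4}.
\end{equation}
\end{proposition}

The proof has three steps. In a product of two fields we suppress the spatial shifts of the factors, since all estimates are uniform in them.

\subsubsection{Step I}
We show that $(\mathrm F_a)$ implies, for $0<s<\frac32-\frac a2$ and $K\leq\sqrt N$,
\begin{equation}\label{E:I}
[\bP_{>K}\Lambda_h]_{K^{-a}}\lesssim K^{-s}+K^{-1/2}N^{-1/4}.
\end{equation}
By \eqref{E:pairs} we may assume $K\geq8$. By Corollary \ref{C:rep}, it suffices to bound $\bP_{>K}e^{-\cH/N}\tilde u\tilde u$. Let $K'=K/4$. The two factors commute, so
\[
\tilde u\tilde u=\tilde u_{\leq K'}\tilde u_{\leq K'}+\sum_{L>K'}(\tilde u_{\leq L}\tilde u_L+\tilde u_{\leq L/2}\tilde u_L).
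\]
The two kinds of summands are treated alike. The tilde is an average over shifts, and we drop it when it is not needed.

We use two product estimates. First, by \eqref{E:CCR}, Cauchy-Schwarz and \eqref{E:energy},
\[
\|\tilde u_{\leq L}(x)^*\Xi\|^2\lesssim LN^{-1}\la\Xi,\cH\Xi\ra+N^{-1}\min(L,\sqrt N)^3\|\Xi\|^2 .
\]
Hence, in operator norm,
\begin{equation}\label{E:left}
\|e^{-\cH/N}\tilde u_{\leq L}(x)\|\lesssim L^{1/2}.
\end{equation}
Second, suppose that $g$ maps $\cM_E$ into $\cM_{E+7}$, and that one of $f,g$ has spatial frequency $\lesssim L$. Then \eqref{E:trace} gives
\begin{equation}\label{E:bern}
\|fg\|_2\lesssim L^{3/2}\|f\|_2\|g\|_2,
\end{equation}
where $\|f\|_2$ is taken on $\cM_{E+7}$.

For the low frequencies, write
\[
u_{\leq K'}u_{\leq K'}=u_{\leq K'}\mathsf r_{K'}+\mathsf r_{K'}\mathsf a_{K'}+\mathsf a_{K'}\mathsf a_{K'}.
\]
The last term is annihilated by $\bP_{>K}$. By \eqref{E:left}, the first contributes $K^{1/2}\eta(K)=K^{-3/2}+N^{-1/2}$. So does the second, by \eqref{E:bern} applied to each $P_L\mathsf a_{K'}$.

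For $L>K'$, split the right factor $u_L$ into $u_L^\off+u_L^\on$. By \eqref{E:left} and \eqref{E:off}, the terms with $u_L^\off$ contribute
\[
\sum_{L>K'}L^{1/2}\eta(L)\la L^2/N\ra^{-1}\lesssim K^{-3/2}+N^{-1/2}\log(2\sqrt N/K).
\]
This is bounded by the right side of \eqref{E:I}.

It remains to treat $u_{L'}u_L^\on$ for $L'\leq L\lesssim\sqrt N$. If $L'>L^{1/2}$, we split $u_{L'}$ as well. By \eqref{E:bern},
\[
\sum_{L^{1/2}<L'\leq L}\|u_{L'}^\off u_L^\on\|_2\lesssim\sum_{L^{1/2}<L'\leq L} L'^{3/2}\eta(L')L^{-1}\lesssim L^{-5/4}+N^{-1/2}.
\]
Since $s<5/4$, the sum over $K'<L\lesssim\sqrt N$ is acceptable.

We are left with $fu_L^\on$, where $f=u_{L'}^\on$ if $L'>L^{1/2}$, and $f=u_{L'}$ otherwise. With $\delta=L^{-a}$, in both cases
\[
\|f\|_2+\delta[\sL f]_\delta\lesssim1/L'.
\]
In the first case this follows from $(\mathrm F_a)$, because $\delta[\,\cdot\,]_\delta$ increases with $\delta$. In the second it follows from \eqref{E:F}, because $L'\lesssim N^{1/4}$ and $\delta\leq1/L'$.

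On $[0,\delta]$, Duhamel's formula and $(\mathrm F_a)$ write $u_L^\on\Psi$ as a superposition of free waves $e^{-itS^2}G$, each restricted to a subinterval. Here $G\in L^2(\R^3;\cM_E)$ has frequency $\sim L$, and the total mass is $\lesssim L^{-1}$. Each $G$ is independent of time. Therefore $f(t,x_1)e^{-itS_2^2}G(x_2)$ solves the two-particle free equation with data and $L^1_tL^2$ source of size $\lesssim\|G\|/L'$. Lemma \ref{L:bil} now gives
\[
\delta^{1/2}[fu_L^\on]_\delta\lesssim L'L^{-1/2}\cdot L'^{-1}\cdot L^{-1},\qquad\text{so}\qquad[fu_L^\on]_{K^{-a}}\lesssim L^{-\frac32+\frac a2}.
\]
Summing over $L'\leq L$ costs a logarithm. Summing over $L>K'$ then gives $K^{-s}$, and \eqref{E:I} follows.

\subsubsection{Step II}
We show that \eqref{E:I} implies
\begin{equation}\label{E:II}
[\sL u_L^\on]_{L^{-a}}\lesssim L^{\frac12-s}+L^{-\frac12}.
\end{equation}
We may assume $L\leq4\sqrt{EN}$. Let $K=cL$, where $c\leq\frac1{16}$ is a dyadic constant so small that $K\leq\sqrt N$. If $K<1$, then $L$ is bounded and \eqref{E:F} suffices.

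On $\cM_E$ we have $\sL u_L^\on=\theta(\omega/L^2)\Pi P_LF$, since this field lowers the energy. Also $F$ is an average of products $u^*\Lambda_h$. We split $\Lambda_h=\bP_{>K}\Lambda_h+\bP_{\leq K}\Lambda_h$.

For $\Xi\in L^2(\R^3;\cM_E)$, estimates \eqref{E:trace} and \eqref{E:energy} give $\|u(x+h)P_L\Xi(x)\|_{L^2}\lesssim L^{1/2}\|\Xi\|_{L^2}$. By duality,
\[
\|\Pi P_L(u^*G)\|_{L^2}\lesssim L^{1/2}\|G\|_{L^2}.
\]
So $\bP_{>K}\Lambda_h$ contributes $L^{1/2-s}+N^{-1/4}\lesssim L^{1/2-s}+L^{-1/2}$.

In $P_L(u^*\bP_{\leq K}\Lambda_h)$, only the pieces $u_{L'}^*$ with $L'\sim L$ appear. The product $(u_{L'}^\on)^*\bP_{\leq K}\Lambda_h$ is supported in $\omega\leq7K^2<L^2/16$, so it is annihilated by $\theta(\omega/L^2)$. For the other part, \eqref{E:off} gives $\|\Pi\,u_{L'}^\off(t,x)^*\|\lesssim L^{-1/2}$, while $\|\bP_{\leq K}\Lambda_h\|_2\lesssim1$. This proves \eqref{E:II}.

\subsubsection{Step III}
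By \eqref{E:II}, we obtain $(\mathrm F_{a'})$ whenever $\frac12<a'\leq a$ and $a'\geq\frac32-s$. Thus $(\mathrm F_a)$ implies $(\mathrm F_{a'})$ for $\max(\frac a2,\frac12)<a'\leq a$. The statement $(\mathrm F_2)$ holds because $\|\sL u_L^\on\|_2\lesssim L^2\|u_L\|_2$. We deduce $(\mathrm F_{21/20})$ and then $(\mathrm F_{5/9})$. Since $\frac65<\frac32-\frac5{18}$, Step I now gives \eqref{E:core}. This proves Proposition \ref{P:core}.

\subsection{Estimate for the Interaction Part}

Fix $k\geq1$ and $\tau=(k+2)/N$. Choose $\epsilon=\epsilon(k)$ small, and then $N_0(k)$ large, so that \eqref{E:spect} holds and Proposition \ref{P:corr} gives
\begin{equation}\label{E:R}
\begin{gathered}
\|\cR^1\Psi\|_{\infty;k}+\|\bD\cR^1\Psi\|_{3;k}+\|\bD\cR^2\Psi\|_{2;k-1}+\|\cR^2\Psi\|_{6;k-1}\leq1,\\
\|\cR^2\Psi\|_{3;k-1}\leq N^{-1/4}
\end{gathered}
\end{equation}
for all unit $\Psi\in\cM_E$. Indeed, these five norms are at most $C_k$ times $N^{-1/6}$, $\epsilon$, $\epsilon$, $N^{-1/6}$ and $N^{-5/12}$. Choose $c_k$ so that $1\leq M\leq c_kN^{2/3}$ implies $N\geq N_0(k)$ and $2M\leq M_*$. Then \eqref{E:main-energy} follows from \eqref{E:marg} and \eqref{E:A}.

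For \eqref{E:main}, we may take $j=1$ by symmetry, the sign $+$ by taking adjoints, and $T=1$ by time translation. Time norms below are over $[0,1]$. Let $A=u\Psi(t)$ and $\Gamma=\Lambda_h\Psi(t)$. By \eqref{E:marg},
\[
B^+_{h,1}\gamma_N^{(k+1)}=\nu_{k+1}\big\la u(x_1')\cdots u(x_k')A(x_1+h),\ u(x_2)\cdots u(x_k)\Gamma(x_1+\tfrac h2)\big\ra.
\]
Replace $P_{\leq M}S$ by $\bD$ in each variable, and use the Leibniz rule for differences in $x_1$. The left side of \eqref{E:main} is then at most $C^k(\mathrm I+\mathrm{II})$, where
\begin{align*}
\mathrm I&=\sup_y\big\|\,|\bD A(x)|_k\,|\Gamma(x+y)|_{k-1}\big\|_{L^1_tL^2_x},\\
\mathrm{II}&=\big\|\,|A|_k\big\|_{L^2_tL^\infty_x}\big\|\,|\bD\Gamma|_{k-1}\big\|_{L^2_tL^2_x}.
\end{align*}

Let $\Phi=\Psi_\tau/\|\Psi_\tau\|\in\cM_E$, and note that $\|\Psi_\tau\|\leq C^k$. Put
\[
X=e^{-\tau S^2}u(t,x)\Phi,\qquad Z_{h'}=e^{-\tau(2-\triangle/2)}\Lambda_{h'}(t,x)\Phi.
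\]
By the definition of $\cR^d$ and \eqref{E:spect}, pointwise in $(t,x)$,
\begin{align*}
|A|_k&\leq C^k\|X\|+|\cR^1\Psi(t)|_k,\\
|\Gamma|_{k-1}&\leq C^k\int p_\tau(h,h')\|Z_{h'}\|\,dh'+|\cR^2\Psi(t)|_{k-1}.
\end{align*}
The same inequalities hold with $\bD$ applied in $x$. It remains to estimate $X$ and $Z=Z_{h'}$. The constants from now on do not depend on $k$, since we only use $\tau\geq1/N$.

Split $X=X^\off+\sum_{L\lesssim\sqrt N}X_L$, where $X_L=e^{-\tau S^2}u_L^\on\Phi$. By Bernstein's inequality and \eqref{E:off},
\[
\|X^\off\|_{L^\infty_tL^\infty_x}+\|\bD X^\off\|_{L^\infty_tL^3_x}\lesssim\sum_LL^{3/2}\eta(L)\la L^2/N\ra^{-1}\lesssim1.
\]
By $(\mathrm F_{5/9})$, on every interval $J$ with $|J|\lesssim L^{-5/9}$,
\begin{equation}\label{E:XL}
\|\bD X_L\|_{L^\infty_JL^2}+\|\sL\bD X_L\|_{L^1_JL^2}\lesssim1,
\end{equation}
and the same holds for $LX_L$. We apply \eqref{E:strich} on $O(L^{5/9})$ such intervals and obtain
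\begin{equation}\label{E:XS}
\|\bD X_L\|_{L^2_tL^6_x}\lesssim L^{5/18},\qquad\|X_L\|_{L^2_tL^\infty_x}\lesssim L^{-1/2+5/18}.
\end{equation}
In particular $\|X\|_{L^2_tL^\infty_x}\lesssim1$.

Since $P_K=P_K\bP_{>K/4}$ for $K\geq4$, estimate \eqref{E:core} and the heat factor in $Z$ give, for all $K$,
\begin{equation}\label{E:ZK}
\|P_KZ\|_{L^2_{t,x}}\lesssim\big(K^{-6/5}+K^{-1/2}N^{-1/4}\big)\la K^2/N\ra^{-1}.
\end{equation}
Summing in $K$, we get $\|Z\|_{L^2_tH^1_x}\lesssim1$. By \eqref{E:core}, \eqref{E:ZK} and Bernstein's inequality,
\begin{equation}\label{E:Z3}
\|\bP_{>K}Z\|_{L^2_tL^3_x}\lesssim K^{-7/10}+N^{-1/4}\log N,\qquad K\leq\sqrt N.
\end{equation}

Together with \eqref{E:R}, these bounds give $\mathrm{II}\leq C^k$ and $\|\,|\Gamma|_{k-1}\|_{L^2_tL^6_x}\leq C^k$. The latter controls the contributions of $X^\off$ and $\cR^1$ to $\mathrm I$, since they are bounded in $L^\infty_tL^3_x$. The products of $\bD X_L$ with $\cR^2$ contribute $\sum_{L\lesssim\sqrt N}L^{5/18}N^{-1/4}\lesssim1$.

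The last terms are the products of $\|\bD X_L\|$ with a translate of $\|Z\|$. Take $K\sim L^{4/9}$. By \eqref{E:XS} and \eqref{E:Z3}, the part $\bP_{>K}Z$ contributes
\[
L^{5/18}\big(L^{-14/45}+N^{-1/4}\log N\big)=L^{-1/30}+L^{5/18}N^{-1/4}\log N,
\]
which is summable over $L\lesssim\sqrt N$.

For the other part, let $Z'=P_{K'}\bP_{\leq K}Z$ with $K'\leq2K\lesssim N^{2/9}$. By \eqref{E:ZK},
\[
\|Z'\|_{L^2_{t,x}}+K^{-2}\|\sL Z'\|_{L^2_{t,x}}\lesssim K'^{-6/5}.
\]
Divide $[0,1]$ into intervals $J$ of length $K^{-2}\lesssim L^{-5/9}$. On each of them,
\[
\|Z'\|_{L^\infty_JL^2}+\|\sL Z'\|_{L^1_JL^2}\lesssim z_J:=K\|Z'\|_{L^2_JL^2}+K^{-1}\|\sL Z'\|_{L^2_JL^2},
\]
and $\sum_Jz_J^2\lesssim K^2K'^{-12/5}$. Apply Lemma \ref{L:bil} to $Z'(t,x_1)\otimes\bD X_L(t,x_2)$ on each $J$, using \eqref{E:XL}. The product of the norms is then bounded in $L^2_{t,x}$ by $K'L^{-1/2}\cdot KK'^{-6/5}$. The sum over $K'$ is $\lesssim KL^{-1/2}\sim L^{-1/18}$, which is summable in $L$. Hence $\mathrm I\leq C^k$, and Theorem \ref{T:main} is proved.

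\section{Proof of Theorem \ref{T:sharp}}\label{S:sharp}

Throughout, $\Psi\in\cM_E$ is a unit vector. The notation $o(1)$ refers to $N\to\infty$ with $K$ and the test functions fixed, uniformly in $\Psi$. Put
\[
Y(x)=u_{\leq K}(x)^2,\qquad\varrho_N(h)=\int p_{1/N}(h,h')\,dh',\qquad\kappa_N=\int V_N\varrho_N.
\]
By the Feynman-Kac formula and Jensen's inequality, $\varrho_N\geq\exp(-\|(-2\triangle)^{-1}v\|_{L^\infty})$. This $L^\infty$ norm is $O(N^{\beta-1})$, so $\kappa_N\sim1$.

\subsection{The Leading Part of the Correlations}

\begin{lemma}\label{L:OPE}
Uniformly for $0\leq s\leq1/N$,
\[
\int V_N(h)\,\|e^{-s\cH}\Lambda_h\Psi_s-\varrho_N(h)Y\Psi\|_{L^2}\,dh\lesssim K^{-1/2}+o(1).
\]
\end{lemma}

\begin{proof}
Apply \eqref{E:rep} to $\Psi_s$. By \eqref{E:trace} and Lemma \ref{L:low}, replacing both factors $\tilde u$ by $\tilde u_{\leq K}$ costs $O(K^{-1/2})$. By \eqref{E:hier}, \eqref{E:row} and \eqref{E:pairs}, the commutator of $u_{\leq K}(x_1)u_{\leq K}(x_2)$ with $\cH$ has norm at most $C_K$ from $\cM_E$ to $L^2(\R^6;\mathcal F)$. So removing the exponentials of $\cH$ costs $C_K/N$. The remaining function has frequencies at most $2K$, and the measure $V_N(h)p_{1/N}(h,h')$ concentrates at $h'=0$. Hence the heat factors and the shifts can be removed at cost $o(1)$.
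\end{proof}

Let $\zeta$ be a real even Schwartz function with $\zeta(0)=1$ and with $\hat\zeta$ supported in $\frac14\leq|\xi|\leq\frac12$. Let $g$ be a Schwartz function with $\hat g$ compactly supported. Set
\[
\vartheta=-2\triangle[\zeta(M\cdot)],\qquad\sT=\iint g(x)\vartheta(h)\Lambda_h(x)\,dx\,dh.
\]
The operator $\sT$ removes two particles with nearly opposite momenta of size $M$. We have $\|\vartheta\|_{L^2}\sim M^{1/2}$ and $\|\vartheta\|_{L^1}\sim M^{-1}$.

\begin{lemma}\label{L:T}
With constants depending on $g$,
\[
\Big\|N\sT\Psi+\kappa_N\int gY\Psi\,dx\Big\|\lesssim K^{-1/2}+o(1),\qquad\sup_h\|\Lambda_h\sT\Psi\|_{L^2}\lesssim N^{-1}.
\]
\end{lemma}

\begin{proof}
Integrate \eqref{E:duh}, with $k=2$ and $\tau=1/N$, against $g(x)\vartheta(h)$. The operator $e^{-s\cS_2}$ turns this test function into $g_s\vartheta_s$, where $g_s=e^{-s(2-\triangle/2)}g$ and $\vartheta_s=e^{2s\triangle}\vartheta$. We have
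\[
|\vartheta_s(h)|\lesssim M^2e^{-csM^2}\la Mh\ra^{-4},\qquad\int_0^\infty\vartheta_s(h)\,ds=\zeta(Mh).
\]
Since $M^2\tau\geq N^{1/3}$, the first term of \eqref{E:duh} is $O(N^{-2})$. By \eqref{E:row} and \eqref{E:pairs}, the term $\cW_2'$ contributes $\lesssim\int\|\vartheta_s\|_{L^1}ds\lesssim M^{-3}\leq N^{-2}$. The pair term is
\[
-\frac1N\int_0^\tau\!\iint V_N(h)\vartheta_s(h)g_s(x)\,e^{-s\cH}\Lambda_h(x)\Psi_s\,dx\,dh\,ds.
\]
Since $M=o(N^\beta)$, we have $\int V_N(h)|\zeta(Mh)-1|\,dh\to0$. The first estimate now follows from Lemma \ref{L:OPE}.

For the second, we estimate the same three terms in the norm $\|\cdot\|_\cC$, where $\cC$ is one cluster of size two. We use Lemma \ref{L:cluster}. The first term is again $O(N^{-2})$, and the pair term is $O(N^{-1})$. In $\cW_2'$, move the cluster to the right of $u^*$. The commutators give $N^{-1}$ times a cluster of size four, whose norm is $O(N^{1/4})$. By \eqref{E:row}, the remaining term is bounded by the norm with a marked cluster $(n_0,r)=(3,2)$ and a pair, which is $O(1)$. So $\cW_2'$ contributes $O(M^{-3})$.
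\end{proof}

\subsection{Proof of part (ii)}
Choose $g$ with $\int g\phi^2\neq0$. Convergence of $\gamma_N^{(1)}(0)$ to a projection implies $\gamma_N^{(2)}(0)\to|\phi\ra\la\phi|^{\otimes2}$. Hence $\|\int gY\Psi\|\to|\int g(P_{\leq K}\phi)^2|$. Taking $K$ large in Lemma \ref{L:T}, we get $\|\sT\Psi\|\gtrsim1/N$.

Both variables of the kernel $\mathsf t(x_1,x_2)=g(x)\vartheta(h)$ have frequencies in $[M/5,M]$. Therefore
\[
\|\sT\Psi\|\lesssim M^{-3/2}\big(\Tr P^{(2)}_{\leq M}S^{(2)}\gamma_N^{(2)}(0)\big)^{1/2},
\]
which gives the first claim.

For the second, write $\sT=\int\sT_y\,u'(y)\,dy$, where $\sT_y=\int\mathsf t(z,y)u(z)\,dz$ and $u'$ is $u$ restricted to frequencies in $[M/5,M]$. As an operator, $\mathsf t$ has norm $\lesssim M^{-1}$ and Hilbert-Schmidt norm $\lesssim M^{1/2}$. By \eqref{E:CCR}, for $\Xi$ with at most $N$ particles,
\[
\int\|\sT_y^*\Xi\|^2dy\lesssim(M^{-2}+M/N)\|\Xi\|^2\lesssim(M/N)\|\Xi\|^2 .
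\]
Thus $N^{-2}\lesssim(M/N)\|u'\Psi\|_{L^2}^2$. It follows that $\|S^2u\Psi\|^2_{L^2}\gtrsim M^3/N$, which is the second claim.

\subsection{Proof of part (i)}
Fix $g\geq0$ as above with $\|g\|_{L^2}=1$. For small $\delta>0$, let $f=\delta^{3/2}g(\delta\cdot)$ and $\phi=(f+g)/\|f+g\|_{L^2}$. Then $\phi\geq\max(f,g)/2$, and $\la\phi^{\otimes N},\cH\phi^{\otimes N}\ra\leq CN$ uniformly in $\delta$. Let $\chi_0\in C_c^\infty(-1,1)$ equal $1$ on $[0,\frac12]$. For $E$ large, independent of $\delta$, the vector $\chi_0(\cH/EN)\phi^{\otimes N}$ has norm at least $\frac12$. Let $\psi_N(0)=\Psi\in\cM_E$ be its normalization, as in the cutoff procedure of \cite{ESY2}.

On the $N$-particle sector, let $\mathcal Q=1-u(\phi)^*u(\phi)$. By \eqref{E:row} and \eqref{E:energy}, $\|[u(\phi),\cH]\Theta\|\lesssim N^{-1/2}\|\cH^{1/2}\Theta\|$. Hence
\[
|\la\Theta',[\mathcal Q,\cH]\Theta\ra|\lesssim N^{-1}\|\cH^{1/2}\Theta'\|\,\|\cH^{1/2}\Theta\|.
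\]
Since $\mathcal Q\phi^{\otimes N}=0$, writing $\chi_0$ as a Fourier integral gives $\la\Psi,\mathcal Q\Psi\ra\lesssim1/N$. The same bound gives $\la\Psi(t),\mathcal Q\Psi(t)\ra\lesssim t+1/N$. Consequently
\begin{equation}\label{E:close}
\Tr\big|\gamma_N^{(4)}(t)-|\phi\ra\la\phi|^{\otimes4}\big|\lesssim(t+1/N)^{1/2}.
\end{equation}

We test against $J=f(x_1)\,\mathsf t(x_2,x_3)\,g(x_1')g(x_2')g(x_3')$. It satisfies $P^{(3)}_{\leq M}J=J$ and $\|(R^{(3)})^{-1}J\|_{L^2}\leq C_\delta M^{-3/2}$. So it suffices to show that $|\int J\,B_{N,1,4}\gamma_N^{(4)}(t)|\gtrsim1/N$.

Write $\Psi$ for $\Psi(t)$. By \eqref{E:marg} and the second estimate of Lemma \ref{L:T},
\begin{align*}
\Big|\int JB^+_{h,1}\gamma_N^{(4)}\Big|&=\nu_4\Big|\int f(x)\la u(g)^3u(x+h)\Psi,\ u(x+h)u(x)\sT\Psi\ra dx\Big|\\
&\lesssim\delta^{3/2}N^{-1}.
\end{align*}
On the other hand,
\[
\int JB^-_{h,1}\gamma_N^{(4)}=\nu_4\int g(y)\la u(g)^2u(y+h)u(y)\Psi,\ u(f)u(y+h)\sT\Psi\ra dy.
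\]
We integrate against $V_N(h)$, and use Lemma \ref{L:OPE} in the left slot and Lemma \ref{L:T} in the right slot. After multiplication by $-N$, the result is
\[
\kappa_N^2\int g(y)\Big\la u(g)^2Y(y)\Psi,\ u(f)u(y)\int gY\Psi\,dx\Big\ra dy+O(K^{-1/2})+o(1).
\]
Up to the factor $\nu_4^{-1}\to1$, this integral is the expectation in $\gamma_N^{(4)}(t)$ of an operator of norm at most $C_K$. For large $K$ we have $P_{\leq K}\phi=\phi$. The expectation in $\phi^{\otimes4}$ is then
\[
\la g,\phi\ra^2\la f,\phi\ra\int g\phi^2\int g\phi^3,
\]
which is bounded below independently of $\delta$ and $K$. Choose $\delta$ small and $K$ large, and then choose $T_0$ small using \eqref{E:close}. This completes the proof of Theorem \ref{T:sharp}.

\section{Collapsing and Strichartz Estimates}\label{S:tools}

All functions in this section take values in a Hilbert space. For a Fourier multiplier $\sigma$ on $\R^3\times\R^3$, the Cauchy-Schwarz inequality in Fourier space gives the trace inequality
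\begin{equation}\label{E:trace}
\int\|(\sigma f)(x,x+h)\|^2dx\lesssim\sup_P\int|\sigma(p,P-p)|^2dp\;\|f\|_{L^2}^2 .
\end{equation}
Next, normal ordering with \eqref{E:CCR} and the inequality
\[
2|\la u(y')G(y),u(y)G(y')\ra|\leq\|u(y')G(y)\|^2+\|u(y)G(y')\|^2
\]
give
\begin{equation}\label{E:creation}
\begin{aligned}
\Big\|\int Q(x-y)u^*(y)G(y)\,dy\Big\|^2\leq{}&\frac1N\int|Q(x-y)|^2\|G(y)\|^2dy\\
&+\iint|Q(x-y)||Q(x-y')|\,\|u(y')G(y)\|^2dy\,dy'.
\end{aligned}
\end{equation}

\begin{lemma}\label{L:cluster}
\textup{(a)} For $s\geq0$, the operator $e^{-s\cH}$ is a contraction in the norms $\|\cdot\|_\cC$ and $\|\cdot\|_{r;0,\cC}$.

\textup{(b)} We have $\|e^{-\cH/N}\Theta\|_\cC\leq C_\cC\|\Theta\|$, with $C_\emptyset=1$.
\end{lemma}

\begin{proof}
Since $v\geq0$, the Trotter formula gives $\|e^{-s\cH}\Theta\|_{\mathfrak K}\leq e^{-s\cH_0}\|\Theta\|_{\mathfrak K}$ pointwise in the particle positions. Our norms are monotone in this pointwise norm, so we may replace $\cH$ by $\cH_0$. Now $u(x)e^{-s\cH_0}=e^{-s\cH_0}(e^{-sS^2}u)(x)$, and $e^{-sS^2}$ is an average over shifts. This proves (a).

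For (b), let $\breve u=e^{-S^2/2N}u$ and $\Theta'=e^{-\cH_0/2N}\Theta$. We must bound $e^{-\cH_0/2N}$ times a product of factors $\breve u$, applied to $\Theta'$. For every $j$,
\begin{equation}\label{E:free}
\|S^{\otimes j}u^j\Theta'\|\leq\|(\cH_0/N)^{j/2}\Theta'\|\leq C_j\|\Theta\|.
\end{equation}
So it suffices to convert each factor $\breve u$ into a factor $Su(z)$, where $z$ is a new variable integrated in $L^2$.

A single factor at an arbitrary point is converted at cost $N^{1/4}$, because $\int e^{-\la p\ra^2/N}\la p\ra^{-2}dp\lesssim N^{1/2}$. This settles a marked cluster with $r=\infty$, and it allows us to shrink any cluster. A pair measured in $H^{1/2}\subset L^2\cap L^3$ is converted at cost $O(1)$. This follows from the proof of \eqref{E:trace} and the bound $\la P\ra\int\la p\ra^{-2}\la P-p\ra^{-2}dp\lesssim1$. It settles the unmarked clusters and the case $(n_0,r)=(2,3)$. By H\"older's inequality, the only remaining case is a triple measured in $L^2$ at cost $O(1)$.

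Here \eqref{E:trace} alone would lose a logarithm, and we use \eqref{E:CCR}. Decompose the three factors with sharp dyadic cutoffs, and single out a factor of lowest frequency $K$. We obtain three sums of the form $\sum_K\breve u_K(x)G_K(x)$, where $G_K$ is a pair with both frequencies $\gtrsim K$. By Cauchy-Schwarz and \eqref{E:CCR},
\begin{align*}
\sum_KK^{-1}\|\breve u_K(x)^*\Xi\|^2&\lesssim\sum_K\Big(\|Su_K\Xi\|_{L^2}^2+\frac{K^2}Ne^{-cK^2/N}\|\Xi\|^2\Big)\\
&\lesssim\|(1+\cH_0/N)^{1/2}\Xi\|^2.
\end{align*}
By duality, for each $x$,
\[
\Big\|e^{-\cH_0/2N}\sum_K\breve u_K(x)G_K(x)\Big\|^2\lesssim\sum_KK\|G_K(x)\|^2 .
\]
Let $\ell=\min(\la p_1\ra,\la p_2\ra)$ for the two frequencies in $G_K$. Apply \eqref{E:trace} with $\sigma=\mathbf 1_{\ell\gtrsim K}\,\ell^{1/4}\la p_1\ra^{-1}\la p_2\ra^{-1}$, for which the supremum is $\lesssim K^{-1/2}$. Since $\sum_{K\lesssim\ell}K^{1/2}\ell^{-1/2}\lesssim1$, the sum $\sum_KK\|G_K\|_{L^2}^2$ is bounded by the squared norm with both factors converted. Now \eqref{E:free} finishes the proof.
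\end{proof}

We use the endpoint Strichartz estimate of Keel and Tao \cite{KT} in the following form. For $t_0$ in an interval $J$,
\begin{equation}\label{E:strich}
\|X\|_{L^2_JL^6(\R^3)}\lesssim\|X(t_0)\|_{L^2}+\|(i\partial_t-S^2)X\|_{L^1_JL^2}.
\end{equation}
The Hilbert-valued version follows from the scalar one by Minkowski's inequality. The last lemma is Bourgain's bilinear estimate \cite{Bourgain}, for functions that need not be products; compare the collapsing estimate of \cite{KM}.

\begin{lemma}\label{L:bil}
Let $X(t,x_1,x_2)$ have frequencies $|p_1|\lesssim L'$ and $|p_2|\sim L$, where $L'\lesssim L$. For $t_0\in J$, uniformly in $h$,
\[
\|X(t,x,x+h)\|_{L^2(J\times\R^3)}\lesssim L'L^{-1/2}\big(\|X(t_0)\|_{L^2}+\|(i\partial_t-S_1^2-S_2^2)X\|_{L^1_JL^2}\big).
\]
\end{lemma}

\begin{proof}
By Duhamel's formula, it suffices to treat free solutions. The Fourier transform of $X(t,x,x+h)$ at $(\omega,P)$ is an integral against the measure $\delta(\omega-\la p\ra^2-\la P-p\ra^2)\,dp$, restricted to $|p|\lesssim L'$. This measure lives on a sphere of some radius $\rho$ and has mass $\lesssim\min(\rho,L')^2/\rho$. If $L'\ll L$, then $\rho\sim L$. Otherwise $\rho\lesssim L\sim L'$. In both cases the mass is $\lesssim L'^2/L$. The claim follows from Cauchy-Schwarz and Plancherel.
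\end{proof}

\appendix

\section{The Limit Points}\label{A:top}

We call $\{\gamma^{(k)}\}$ a \emph{limit point} if, along a subsequence, $\gamma_N^{(k)}(t)\rightharpoonup\gamma^{(k)}(t)$ weakly in the Hilbert-Schmidt class for all $k$ and all $t\in[0,T]$. This includes the limit points for the product topologies used in \cite{ESY3,CH1,CH2}. Since the traces are bounded, the convergence also holds against compact operators.

\begin{proof}[Proof of Corollary \ref{C:limit}]
Letting $N\to\infty$ and then $M\to\infty$ in \eqref{E:main-energy}, we get $\Tr S^{(k)}\gamma^{(k)}(t)\leq C^k$. By \eqref{E:trace}, $B^\pm_{h,j}\gamma^{(k+1)}(t)$ is therefore continuous in $h$ as a distribution.

Let $\rho\in C_c^\infty(\R^3)$ be a probability density, and let $J$ be an operator on $L^2(\R^{3k})$ with kernel in $C_c^\infty$. The operator $J\rho(x_{k+1}-x_j)S_{k+1}^{-1}$ is compact, and $\Tr S_{k+1}\gamma_N^{(k+1)}S_{k+1}\leq E_0+1$. It follows that
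\[
\int\rho(h)B^\pm_{h,j}\gamma_N^{(k+1)}(t)\,dh\longrightarrow\int\rho(h)B^\pm_{h,j}\gamma^{(k+1)}(t)\,dh
\]
in distributions, for each $t$. By lower semicontinuity of the norm and Fatou's lemma, the limit satisfies \eqref{E:main} for every $M$. Let $M\to\infty$, and then let $\rho$ tend to the Dirac mass at $0$. We obtain
\[
\int_0^T\|S^{(k)}B^\pm_{0,j}\gamma^{(k+1)}(t)\|_{L^2_{\bx,\bx'}}dt\leq C^k(1+T),
\]
which implies \eqref{E:KM}.
\end{proof}

\end{document}
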